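\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\Real}{\operatorname{Re}}

\begin{document}
\title{Explicit bounds for the defocusing, quintic nonlinear Schr{\"o}dinger equation in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract:} We bound solutions of the defocusing quintic Schr{\"o}dinger equation on the line explicitly in terms of their mass. If the mass is at most $M$, with $M \geq 1$, then the global $L^{6}_{t,x}$ norm is at most $\exp(C_{\epsilon} M^{2 + \epsilon})$. For $0 < s \leq 1$ the $\dot{H}^{s}$ norm grows, over all time, by at most a power of $M$. When $s > \frac{1}{2}$ this power is $M^{s}$, which is optimal. The bounds previously known came from the compactness argument of \cite{D2} and were ineffective. The main new step is an induction on mass for approximate solutions, in which each cut in frequency costs only a power of $M$.

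\section{Introduction}
We consider the Cauchy problem
\begin{equation}\label{1.1}
\aligned
iu_{t} + \Delta u &= F(u) = |u|^{4} u, \\
u(0,x) &= u_{0} \in H^{s}(\R).
\endaligned
\end{equation}

\noindent The scaling $u_{\lambda}(t,x) = \lambda^{1/2} u(\lambda^{2} t, \lambda x)$ preserves both the equation and the $L^{2}$ norm. Local solutions exist for all $s \geq 0$ by \cite{CW}. The mass $\| u(t) \|_{L^{2}}^{2}$ and the energy
\begin{equation}\label{1.2}
E(u(t)) = \frac{1}{2} \int |u_{x}(t,x)|^{2} dx + \frac{1}{6} \int |u(t,x)|^{6} dx
\end{equation}
do not depend on $t$, so $H^{1}$ solutions are global.

Below the energy space, the I-method of \cite{CKSTT1} gave global well-posedness for $s > \frac{1}{3}$ in \cite{DPST}. Dodson \cite{D1} reached $s > \frac{8}{29}$, with an $H^{s}$ bound on $[0,T]$ that grows like a power of $T$. He then proved global well-posedness and scattering for all $u_{0} \in L^{2}(\R)$ in \cite{D2}. As a consequence, $\| u \|_{L^{6}(\R \times \R)}$ and $\sup_{t} \| u(t) \|_{\dot{H}^{s}} / \| u_{0} \|_{\dot{H}^{s}}$ are bounded by some function of the mass. The proof excludes the minimal mass blowup solutions of \cite{TVZ}, and it gives no estimate for this function. The largest possible $L^{6}$ norm is described precisely for small mass in \cite{DMR}. For large mass we know of no earlier explicit bound. Our main result is the following.

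\begin{theorem}\label{t1.1}
Let $M \geq 1$, $\epsilon > 0$ and $\| u_{0} \|_{L^{2}(\R)}^{2} \leq M$. The solution of $(\ref{1.1})$ is global, and
\begin{equation}\label{1.3}
\int_{\R} \int_{\R} |u(t,x)|^{6} dx dt \leq \exp(C_{\epsilon} M^{2 + \epsilon}).
\end{equation}
If in addition $u_{0} \in H^{s}(\R)$, then
\begin{equation}\label{1.4}
\sup_{t \in \R} \| u(t) \|_{\dot{H}^{s}(\R)} \leq \| u_{0} \|_{\dot{H}^{s}(\R)} \cdot
\begin{cases}
C_{s} M^{s}, & \frac{1}{2} < s \leq 1, \\
C_{s,\epsilon} M^{1 - s + \epsilon}, & 0 < s \leq \frac{1}{2}.
\end{cases}
\end{equation}
\end{theorem}

\noindent The proof does not rely on \cite{D2} or on concentration compactness, and all constants are computable. Gaussian data give bounds in the other direction.

\begin{theorem}\label{t1.2}
Let $M \geq 1$ and $u_{0} = M^{1/2} \pi^{-1/4} e^{-x^{2}/2}$. Then for $0 < s \leq 1$,
\begin{equation}\label{1.5}
\int_{\R} \int_{\R} |u|^{6} dx dt \gtrsim M^{2}, \qquad \sup_{t \in \R} \| u(t) \|_{\dot{H}^{s}(\R)} \gtrsim M^{s} \| u_{0} \|_{\dot{H}^{s}(\R)}.
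\end{equation}
\end{theorem}

\noindent Thus $(\ref{1.4})$ is optimal for $\frac{1}{2} < s \leq 1$, and optimal up to $M^{\epsilon}$ at $s = \frac{1}{2}$. We do not determine the best power for $s < \frac{1}{2}$. One would also like to replace the right side of $(\ref{1.3})$ by a polynomial in $M$. We have neither proved nor disproved such a bound.\vspace{5mm}

\noindent The closest work in method is that of Wang \cite{W1}, who gave a direct proof of scattering for the mass-critical equation in two dimensions. The main theorem there is qualitative. Our modified energy is the one used in \cite{W1}, and that paper also combines it with a bilinear virial identity and an absorption between nearby frequency cutoffs. The use of the low frequency energy density as a Morawetz weight appears in \cite{W2}, which builds on ideas of \cite{SZ}. Our inductions on frequency descend from the long-time Strichartz estimates of \cite{D2}. The induction on mass follows the induction on energy of \cite{B} and \cite{CKSTT2}; see \cite{T2} for an exponential bound in the radial energy-critical problem. In our induction the two halves of a solution are never compared with exact solutions. They are treated as approximate solutions with an error of polynomial size, so no stability theorem is needed and the losses only multiply.\vspace{5mm}

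\noindent In $\S 2$ we recall the local theory and define approximate solutions and the modified energy. The increment of this energy is estimated in $\S 3$, and $\S 4$ contains the Morawetz estimates. Theorems $\ref{t1.1}$ and $\ref{t1.2}$ are proved in $\S 5$ and $\S 6$.

\section{Local Well-posedness}
\noindent Throughout, $J$ is a compact time interval. We write $\| \cdot \|_{q}$ for the norm of $L^{q}(\R)$ and $\| \cdot \|_{p,q}$ for the norm of $L_{t}^{p} L_{x}^{q}(J \times \R)$. We put $f^{y}(x) = f(x - y)$. The spectrum of a function is the support of its spatial Fourier transform, which is normalized to be unitary.

\begin{theorem}\label{t2.1}
Let $4 \leq p \leq \infty$ and $\frac{2}{p} + \frac{1}{q} = \frac{1}{2}$. For $t_{0} \in J$,
\begin{equation}\label{2.1}
\| u \|_{p,q} \lesssim \| u(t_{0}) \|_{2} + \| (i \partial_{t} + \Delta) u \|_{1,2}.
\end{equation}
Moreover, if $G \mapsto \int_{J} K(t,\tau) G(\tau) d\tau$ maps $L_{t}^{2} L_{x}^{2}$ to $L_{t}^{p} L_{x}^{q}$ with norm $A$, then the integral restricted to $\tau < t$ does so with norm $\lesssim A$.
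\end{theorem}

\noindent \emph{Proof:} These are the Strichartz estimate and the Christ--Kiselev lemma. See \cite{T1}, \cite{CK}. $\Box$\vspace{5mm}

\noindent We use the following facts from \cite{CW}, \cite{C}, \cite{T1}. Each $u_{0} \in L^{2}$ has a unique maximal solution. On compact subintervals of its lifespan, this solution depends continuously on $u_{0}$ in $C_{t} L_{x}^{2} \cap L_{t,x}^{6}$. If its $L^{6}_{t,x}$ norm over the lifespan is finite, then it is global and scatters. Data in $H^{2}$ give global solutions in $C_{t} H^{2} \cap C_{t}^{1} L^{2}$. By approximation and lower semicontinuity, it therefore suffices to prove Theorem $\ref{t1.1}$ for $u_{0} \in H^{2}$.

We call any $u \in C(J; H^{2}) \cap C^{1}(J; L^{2})$ an \emph{approximate solution}. Its \emph{error} and \emph{defect} are
\begin{equation}\label{2.2}
e(u) = iu_{t} + \Delta u - F(u), \qquad \D(u) = \| e(u) \|_{1,2}.
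\end{equation}
The norm $\| u(t) \|_{2}$ varies by at most $\D(u)$ on $J$. We say that $u$ has mass at most $\mu$ if $\| u \|_{\infty,2}^{2} \leq \mu$. The mass, the defect and $\| u \|_{6,6}$ are unchanged by scaling and by the Galilean transformations $u \mapsto e^{ix\xi_{0} - it\xi_{0}^{2}} u(t, x - 2\xi_{0} t)$.

\begin{lemma}\label{l2.2}
If $\| b \|_{\infty,2} \leq \beta$, then
\begin{equation}\label{2.3}
\| b \|_{4,\infty}^{4} \lesssim \beta^{4} + \beta^{3} \| (i\partial_{t} + \Delta) b \|_{1,2}.
\end{equation}
If $\beta$ is a sufficiently small absolute constant, every approximate solution of mass at most $\beta^{2}$ satisfies $\| u \|_{6,6}^{6} \lesssim 1 + \D(u)$.
\end{lemma}

\noindent \emph{Proof:} Divide $J$ into intervals on which the $L^{1}_{t} L^{2}_{x}$ norm of $(i\partial_{t} + \Delta) b$ is at most $\beta$, apply $(\ref{2.1})$ on each, and sum. This gives $(\ref{2.3})$. For the second claim, insert $\| F(u) \|_{1,2} \leq \beta \| u \|_{4,\infty}^{4}$ into $(\ref{2.3})$ and absorb this term. Then use $\| u \|_{6,6}^{6} \leq \beta^{2} \| u \|_{4,\infty}^{4}$. $\Box$\vspace{5mm}

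\noindent Fix a smooth even function $\phi : \R \rightarrow [0,1]$, equal to $1$ on $[-\frac{1}{2}, \frac{1}{2}]$ and supported in $[-1,1]$. Let $P_{N}$ be the multiplier with symbol $\phi(\xi/N)$, and let $Q_{N} = 1 - P_{N}$. Write $Q_{N} = Q_{N}^{+} + Q_{N}^{-}$, where $Q_{N}^{\pm}$ is the part with $\pm \xi > 0$. The modified energy is
\begin{equation}\label{2.4}
\E_{N}(f) = 2E(P_{N} f) + N^{2} \| Q_{N} f \|_{2}^{2} \sim \int \min(\xi^{2}, N^{2}) |\hat{f}(\xi)|^{2} d\xi + \| P_{N} f \|_{6}^{6}.
\end{equation}
Under scaling, $\E_{\lambda N}(u_{\lambda}) = \lambda^{2} \E_{N}(u)$. Also $\E_{N}(f) \lesssim \E_{1}(f)$ for $N \leq \frac{1}{2}$.

\section{Energy Increment}
\noindent The change in $\E_{1}$ will be measured by the quantity
\begin{equation}\label{3.1}
H(N) = \sum_{\pm} \sup_{y \in \R} \int_{J} \int |u|^{4} |Q_{N}^{\pm} u^{y}|^{2} dx dt,
\end{equation}
which is unchanged when $u$ and $N$ are rescaled together.

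Call convolution in $x$ with a measure of total variation $O(1)$ an \emph{average}. The operators $P_{N}$, $Q_{N}$, $\partial_{x} P_{1}$ and $\partial_{x}^{2} P_{1}$ are averages. Minkowski's inequality and the bound $|f_{1} \cdots f_{6}| \leq \sum_{i \leq 4 < j} |f_{i}|^{4} |f_{j}|^{2}$ give the following rule.

\begin{quote}
$(\ast)$ Form an expression from six factors by taking products, conjugates, absolute values and averages. If four of the factors are $u$ and the other two are $Q_{N} u$ or $Q_{N}^{\pm} u$, then its $L^{1}_{t,x}$ norm is $O(H(N))$.
\end{quote}

\noindent In the same way, such an expression in four factors $u$ and one factor $Q_{N} u$ has $L^{1}_{t} L^{2}_{x}$ norm $\lesssim \sup_{y} \| |u|^{4} Q_{N} u^{y} \|_{1,2}$. For $N' \geq 2N$ we have $Q_{N'}^{\pm} = Q_{N'} Q_{N}^{\pm}$. Hence $(\ast)$ gives
\begin{equation}\label{3.2}
\| Q_{N} u \|_{6,6}^{6} \lesssim H(N), \qquad H(N') \lesssim H(N).
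\end{equation}

Set $\kappa = 2^{-10}$. In this section $u$ is an approximate solution and
\begin{equation}\label{3.3}
M \geq 1, \quad 0 < \Lambda \leq 1, \quad \| u \|_{\infty,2}^{2} \leq M, \quad \sup_{t \in J} \E_{1}(u(t)) \leq \Lambda^{2}, \quad \D(u) \leq \Lambda.
\end{equation}

\begin{theorem}\label{t3.1}
If $(\ref{3.3})$ holds, then
\begin{equation}\label{3.4}
\sup_{t_{1}, t_{2} \in J} |\E_{1}(u(t_{1})) - \E_{1}(u(t_{2}))| \lesssim H(\kappa) + \Lambda \D(u).
\end{equation}
\end{theorem}

\noindent We need a local form of this estimate. Let $\varphi$ be the convolution of $\langle x \rangle^{-2}$ with a nonzero, nonnegative Schwartz function whose spectrum lies in $[-\kappa, \kappa]$. Put $\omega = \varphi^{2}$, normalized so that $\int \omega = 1$. Then $\omega \sim \langle x \rangle^{-4}$, $|\omega'| \lesssim \omega$, and $\omega$ has spectrum in $[-2\kappa, 2\kappa]$. If $f$ has spectrum in $[-1,1]$, then $f$ and $f_{x}$ are convolutions of $f$ with fixed Schwartz functions. Therefore
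\begin{equation}\label{3.5}
|f|^{p} \lesssim \omega \ast |f|^{p} \quad (p = 2, 6), \qquad \omega \ast |f_{x}|^{2} \lesssim \omega \ast |f|^{2}.
\end{equation}
Write
$$a = P_{1} u, \qquad l = P_{\kappa} u, \qquad r = Q_{\kappa} u,$$
and define the smoothed mass and energy densities
$$\sigma_{0} = \omega \ast |a|^{2}, \qquad \sigma_{1} = \omega \ast \big(|a_{x}|^{2} + \tfrac{1}{3} |a|^{6}\big).$$

\begin{lemma}\label{l3.2}
If $(\ref{3.3})$ holds, then $\partial_{t} \sigma_{i} = \partial_{x} j_{i} + s_{i}$ for $i = 0, 1$, where $|j_{i}| \lesssim \sigma_{i}$ and
\begin{equation}\label{3.6}
\| s_{0} \|_{1,1} \lesssim H(\kappa) + M^{1/2} \D(u), \qquad \| s_{1} \|_{1,1} \lesssim H(\kappa) + \Lambda \D(u).
\end{equation}
\end{lemma}

\noindent \emph{Proof:} First, $\| a \|_{\infty}^{4} \leq 4 \| a \|_{6}^{3} \| a_{x} \|_{2} \lesssim 1$, and so also $\| l \|_{\infty} \lesssim 1$. Let $A = -a_{xx} + F(a)$ and $d = P_{1} F(u) - F(a) + P_{1} e(u)$. Then $ia_{t} = A + d$, which gives
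$$\partial_{t} |a|^{2} = -2 \partial_{x} \Imag(\bar{a} a_{x}) + 2 \Imag(\bar{a} d),$$
$$\partial_{t} \big(|a_{x}|^{2} + \tfrac{1}{3} |a|^{6}\big) = 2 \partial_{x} \Imag(\bar{a}_{x} A) + 2 \partial_{x} \Imag(\bar{a}_{x} d) + 2 \Imag(\bar{A} d).$$
Take $j_{0} = -2 \omega \ast \Imag(\bar{a} a_{x})$ and $j_{1} = 2 \omega \ast \Imag(\bar{a}_{x} A)$. By $(\ref{3.5})$ and the bound on $\| a \|_{\infty}$, we have $|j_{i}| \lesssim \sigma_{i}$.

The remaining terms are $\omega$ or $\omega'$ convolved with $\bar{B} d$. Here $B = a$ for $s_{0}$, and $B \in \{ a_{x}, a_{xx}, F(a) \}$ for $s_{1}$. In the first case $\| B \|_{2} \leq M^{1/2}$, and in the second $\| B \|_{2} \lesssim \Lambda$. So $P_{1} e(u)$ contributes the terms with $\D(u)$ in $(\ref{3.6})$.

Now expand $P_{1} F(l + r) - F(l + P_{1} r)$ in powers of $r$. The terms without $r$ cancel, because $P_{1} F(l) = F(l)$. Call the linear part $d_{1}$ and the rest $d_{2}$. Then
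$$d_{1} = P_{1} \mathcal{L} r - \mathcal{L} P_{1} r, \qquad \mathcal{L} r = 3 |l|^{4} r + 2 |l|^{2} l^{2} \bar{r}.$$
This expression vanishes when $r$ is replaced by $P_{1/4} r$. Hence $d_{1}$ has spectrum in $|\xi| \geq \frac{1}{8} - 4\kappa$.

Let $B_{0}$ be $B$ with $l$ in place of $a$. Its spectrum lies in $[-5\kappa, 5\kappa]$, so convolution with $\omega$ or $\omega'$ annihilates $\bar{B}_{0} d_{1}$. We are left with $\overline{(B - B_{0})} d_{1} + \bar{B} d_{2}$, in which every term has at least two factors $r$. When $B = F(a)$, we reduce to degree six using $|F(a) - F(l)| \lesssim |P_{1} r|$ and $|F(a)| \lesssim |a|$. By $(\ast)$, all of these terms are $O(H(\kappa))$ in $L^{1}_{t,x}$. $\Box$\vspace{5mm}

\noindent \emph{Proof of Theorem $\ref{t3.1}$:} Since $\int \sigma_{1} dx = 2E(a)$, the lemma controls the first term of $\E_{1}$. For the second, $Q_{1} F(l) = 0$, so
$$\frac{d}{dt} \| Q_{1} u \|_{2}^{2} = 2 \Imag \int \overline{Q_{1}^{2} r} \, (F(u) - F(l) + e(u)) dx.$$
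Apply $(\ast)$ and the bound $\| Q_{1}^{2} r \|_{2} \leq \Lambda$. $\Box$

\section{Morawetz estimates}
\noindent The first estimate uses the fact that high frequency waves travel faster than the densities $\sigma_{0}$ and $\sigma_{1}$.

\begin{theorem}\label{t4.1}
There is an absolute constant $L \geq 16$ with the following property. Suppose that $(\ref{3.3})$ holds and $M^{1/2} \Lambda \leq 1$. Let $n = 1 + \Lambda^{-2} H(\kappa)$. Then
\begin{equation}\label{4.1}
H(L) \lesssim M^{1/2} \Lambda^{3} n,
\end{equation}
\begin{equation}\label{4.2}
\sup_{y} \| (P_{1} u) (Q_{L} u^{y}) \|_{2,2}^{2} \lesssim M \Lambda^{2} n, \qquad \| Q_{L} u \|_{5,10}^{5} \lesssim \Lambda^{5} n.
\end{equation}
\end{theorem}

\noindent \emph{Proof:} Let $\sigma = M^{-1} \sigma_{0} + \Lambda^{-2} \sigma_{1}$. By Lemma $\ref{l3.2}$, $\partial_{t} \sigma = \partial_{x} j + s$ with $|j| \leq C \sigma$ and $\| s \|_{1,1} \lesssim n$. By $(\ref{3.5})$, $|a|^{2} \lesssim M \sigma$ and $|a|^{6} \lesssim \Lambda^{2} \sigma$. Taking the geometric mean,
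\begin{equation}\label{4.3}
|a|^{4} \lesssim M^{1/2} \Lambda \sigma.
\end{equation}
Put $\Gamma(t,x) = \int_{-\infty}^{x} \sigma$. Then $0 \leq \Gamma \lesssim 1$, the spectrum of $\Gamma$ lies in $[-2\kappa, 2\kappa]$, and $|\Gamma_{t}| \leq C \sigma + \| s(t) \|_{1}$.\vspace{5mm}

\noindent \textbf{Step 1, local smoothing:} Let $iz_{t} + \Delta z = G$, where $z$ has spectrum in $\pm \xi \geq L/2$. Then
$$\frac{d}{dt} \int \Gamma |z|^{2} dx = \int \Gamma_{t} |z|^{2} dx + 2 \int \sigma \Imag(\bar{z} z_{x}) dx + 2 \Imag \int \Gamma \bar{z} G dx.$$
Since $\varphi$ is real and has spectrum in $[-\kappa, \kappa]$,
$$\pm \int \varphi^{2} \Imag(\bar{z} z_{x}) dx = \pm \Imag \int \overline{\varphi z} \, (\varphi z)_{x} dx \geq \Big(\frac{L}{2} - \kappa\Big) \int \varphi^{2} |z|^{2} dx.$$
The weight $\sigma$ is a positive superposition of translates of $\varphi^{2}$, so the same inequality holds with $\sigma$ in place of $\varphi^{2}$. Fix $L$ large compared with $C$. On any interval $J' \subset J$ we obtain
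\begin{equation}\label{4.4}
\int_{J'} \int \sigma |z|^{2} \lesssim \big(1 + \| s \|_{L^{1}(J' \times \R)}\big) \| z \|_{\infty,2}^{2} + \int_{J'} \Big| \int \Gamma \bar{z} G dx \Big| dt.
\end{equation}

Take $z = Q_{L}^{\pm} u^{y}$, for which $\| z \|_{\infty,2} \leq \Lambda$. The spectrum of $\Gamma z$ lies in $\pm \xi > 0$, and $Q_{L}^{\pm} F(l) = 0$. Hence
$$\int \Gamma \bar{z} G dx = \int \overline{Q_{L}(\Gamma z)} \, (F(u) - F(l) + e(u))^{y} dx.$$
Now $|Q_{L}(\Gamma z)|$ is bounded by an average of $|Q_{\kappa}^{\pm} u|$. By $(\ast)$, the last term of $(\ref{4.4})$ is $O(H(\kappa) + \Lambda^{2})$. Therefore
\begin{equation}\label{4.5}
\sup_{y} \int_{J} \int \sigma |Q_{L}^{\pm} u^{y}|^{2} \lesssim \Lambda^{2} n.
\end{equation}
This proves the first bound in $(\ref{4.2})$.\vspace{5mm}

\noindent \textbf{Step 2, Strichartz norms:} Let $W = (|a|^{4} + |Q_{1} u|^{4})^{1/2}$. By $(\ast)$, $\| W Q_{1} u \|_{2,2}^{2} \lesssim H(\kappa)$. So we may divide $J$ into $O(n)$ intervals $J'$ on which
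$$\| s \|_{L^{1}(J' \times \R)} \leq 1, \qquad \| W Q_{1} u \|_{L^{2}(J' \times \R)} \leq \Lambda.$$
In this step all norms are taken over one such $J'$. Note that $\| Q_{1} u \|_{6,6}^{6} \leq \Lambda^{2}$.

For a free wave $\psi = e^{it\Delta} Q_{L}^{\pm} f$, the estimates $(\ref{4.3})$, $(\ref{4.4})$ and $(\ref{2.1})$ give
$$\| W \psi \|_{2,2}^{2} \lesssim M^{1/2} \Lambda \| f \|_{2}^{2} + \| Q_{1} u \|_{6,6}^{4} \| \psi \|_{6,6}^{2} \lesssim \| f \|_{2}^{2}.$$
By duality, $\| \int_{J'} e^{-i\tau\Delta} Q_{L}^{\pm} (WG) d\tau \|_{2} \lesssim \| G \|_{2,2}$ for every $G$.

We have $Q_{L}^{\pm} F(a) = 0$, and $F(u) - F(a) = WG$ with $|G| \lesssim W |Q_{1} u|$. Duhamel's formula and both parts of Theorem $\ref{t2.1}$ now yield
\begin{equation}\label{4.6}
\| Q_{L}^{\pm} u \|_{6,6} + \| Q_{L}^{\pm} u \|_{5,10} \lesssim \Lambda.
\end{equation}
Summing over the intervals $J'$ gives the second bound in $(\ref{4.2})$.\vspace{5mm}

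\noindent \textbf{Step 3, the bound for $H(L)$:} Use $|u|^{4} \lesssim |a|^{4} + |Q_{1} u|^{4}$. By $(\ref{4.3})$ and $(\ref{4.5})$, the first term contributes $O(M^{1/2} \Lambda^{3} n)$ to $H(L)$. By H{\"o}lder's inequality and $(\ref{4.6})$, the second contributes $O(\Lambda^{4/3} \Lambda^{2})$ on each $J'$. This proves $(\ref{4.1})$. $\Box$\vspace{5mm}

\noindent The estimate $(\ref{4.1})$ gains a factor $M^{1/2} \Lambda$, but it has a lower frequency cutoff on the right than on the left. To start an induction on frequency we need a crude bound. It comes from the interaction Morawetz identity of \cite{PV}; see also \cite{CGT}.

In the rest of this section, $v$ is an approximate solution with spectrum in $[-1,1]$ and mass at most $M$, where $M \geq 1$. Set
\begin{equation}\label{4.7}
\rho = |v|^{2}, \qquad K = M^{2} + M^{3/2} \D(v).
\end{equation}

\begin{theorem}\label{t4.2}
We have
\begin{equation}\label{4.8}
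\sup_{y} \| \partial_{x} (v \overline{v^{y}}) \|_{2,2}^{2} + \| v \|_{6,\infty}^{6} \lesssim K.
\end{equation}
\end{theorem}

\noindent \emph{Proof:} Let $e = e(v)$, $p = \Imag(\bar{v} v_{x})$ and $T = 2|v_{x}|^{2} - \frac{1}{2} \rho_{xx} + \frac{2}{3} \rho^{3}$. Then
$$\rho_{t} = -2 p_{x} + 2 \Imag(\bar{v} e), \qquad p_{t} = -T_{x} + \Real(\bar{e} v_{x} - \bar{v} e_{x}).$$
Define
$$\mathcal{M}(t) = \iint_{x > x'} \big( p(x) \rho^{y}(x') - \rho(x) p^{y}(x') \big) dx dx'.$$
Since $v$ and $e$ have spectrum in $[-5,5]$, we have $|\mathcal{M}| \lesssim M^{2}$, and the terms of $\mathcal{M}'$ that contain $e$ are $O(M^{3/2} \| e \|_{2})$. The other terms sum to
$$\int (T \rho^{y} + \rho T^{y} - 4 p p^{y}) dx = 2 \| \partial_{x} (v \overline{v^{y}}) \|_{2}^{2} + \frac{2}{3} \int \big( \rho^{3} \rho^{y} + \rho (\rho^{y})^{3} \big) dx.$$
Integration in time bounds the first term of $(\ref{4.8})$. With $y = 0$ it also gives $\| \rho \|_{4,4}^{4} \lesssim K$. Finally, $\| \rho \|_{\infty}^{3} \leq 3 \| \rho_{x} \|_{2} \| \rho \|_{4}^{2}$. $\Box$\vspace{5mm}

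\noindent For $0 < g \leq 1$, call a symbol $m : \R \rightarrow [0,1]$ \emph{$g$-regular} if $|m^{(i)}| \leq C_{\ast} g^{-i}$ for $i \leq 3$. Here $C_{\ast}$ is an absolute constant, large enough for all the cutoffs below. Let $T_{m}$ be the multiplier with symbol $m$. On functions with spectrum in $[-5,5]$, it is convolution with a kernel $k$ such that $\int \langle y \rangle |k(y)| dy \lesssim g^{-3}$. We have
\begin{equation}\label{4.9}
(i\partial_{t} + \Delta) T_{m} v = |v|^{4} T_{m} v + [T_{m}, |v|^{4}] v + T_{m} e(v).
\end{equation}
Since $\| (\rho^{y})^{2} - \rho^{2} \|_{2} \leq 2|y| \| \rho \|_{\infty} \| \rho_{x} \|_{2}$,
\begin{equation}\label{4.10}
\| [T_{m}, |v|^{4}] v \|_{2} \lesssim g^{-3} \| v \|_{\infty}^{3} \| \rho_{x} \|_{2}, \qquad \int_{J} \| v \|_{\infty}^{3} \| \rho_{x} \|_{2} dt \lesssim K.
\end{equation}

Suppose that $m_{1}$ and $m_{2}$ are $g$-regular, with supports at distance $\gtrsim g$. Then $T_{m_{1}} v \, \overline{T_{m_{2}} v^{y}}$ has spectrum in $|\xi| \gtrsim g$. Expanding both kernels and using $(\ref{4.8})$, we get
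\begin{equation}\label{4.11}
\sup_{y} \| (T_{m_{1}} v) (T_{m_{2}} v^{y}) \|_{2,2} \lesssim g^{-7} K^{1/2}.
\end{equation}

The next lemma controls any set of frequencies that carries little mass, however long $J$ is. Write $U_{g}$ for the $g$-neighborhood of a set $U \subset \R$.

\begin{lemma}\label{l4.3}
Let $\beta$ be a sufficiently small absolute constant, and let $0 < g \leq 1$. Suppose that $\| \hat{v}(t) \|_{L^{2}(U_{g})} \leq \beta$ for all $t \in J$. If $m$ is $g$-regular and supported in $U$, then
\begin{equation}\label{4.12}
\sup_{y} \| |v|^{4} T_{m} v^{y} \|_{1,2} + \| T_{m} v \|_{6,6}^{6} \lesssim g^{-19} K.
\end{equation}
\end{lemma}

\noindent \emph{Proof:} For $j \geq 1$ let $g_{j} = 2^{-j} g$. Choose a $g_{j}$-regular symbol $\chi_{j}$ that equals $1$ on $U_{g - g_{j}}$ and is supported in $U_{g - 3g_{j}/4}$. The supports of $\chi_{j}$ and $1 - \chi_{j+1}$ are at distance at least $g_{j}/4$. Put
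$$b_{j} = T_{\chi_{j}} v, \qquad G_{j} = \sup_{y} \| |v|^{4} b_{j}^{y} \|_{1,2}.$$
Then $\| b_{j} \|_{\infty,2} \leq \beta$. Splitting $v = b_{j+1} + (v - b_{j+1})$ in the factor $|v|^{4}$,
$$G_{j} \lesssim \beta \| b_{j+1} \|_{4,\infty}^{4} + \| v - b_{j+1} \|_{6,\infty}^{3} \sup_{y} \| (v - b_{j+1}) b_{j}^{y} \|_{2,2}.$$
By $(\ref{4.8})$ and $(\ref{4.11})$, the last term is $O(g_{j}^{-9} K^{1/2} \cdot g_{j}^{-7} K^{1/2})$. By $(\ref{2.3})$, $(\ref{4.9})$ and $(\ref{4.10})$,
$$\| b_{j+1} \|_{4,\infty}^{4} \lesssim \beta^{3} (G_{j+1} + g_{j}^{-3} K).$$
Hence
$$G_{j} \leq C \beta^{4} G_{j+1} + C 2^{16j} g^{-16} K.$$

Take $\beta$ so small that $C\beta^{4} \leq 2^{-17}$. The numbers $G_{j}$ are all bounded by $\beta \| v \|_{4,\infty}^{4}$, which is finite. So we may iterate, and we obtain $G_{1} \lesssim g^{-16} K$. Since $T_{m} v = T_{m} b_{1}$, this bounds the first term of $(\ref{4.12})$.

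For the second, apply $(\ref{2.3})$, $(\ref{4.9})$ and $(\ref{4.10})$ to $T_{m} v$, and use $\| T_{m} v \|_{6,6}^{6} \leq \beta^{2} \| T_{m} v \|_{4,\infty}^{4}$. $\Box$\vspace{5mm}

\noindent From now on $\beta$ is fixed so that Lemmas $\ref{l2.2}$ and $\ref{l4.3}$ both apply.

\section{Proof of Theorem $\ref{t1.1}$}
\noindent We may assume that $0 < \epsilon < 1$. The first step is to show that the modified energy is almost conserved for all time.

\begin{theorem}\label{t5.1}
There is $c_{\epsilon} \in (0,1)$ with the following property. Let $M \geq 1$ and $\Lambda > 0$, with $\Lambda^{2} \leq c_{\epsilon} M^{-1-\epsilon}$. Let $u$ be an approximate solution of mass at most $M$, with $\D(u) \leq \Lambda^{2}$. If $\E_{1}(u(t_{0})) \leq \frac{1}{2} \Lambda^{2}$ for some $t_{0} \in J$, then
\begin{equation}\label{5.1}
\sup_{t \in J} \E_{1}(u(t)) \leq \Lambda^{2}, \qquad \| Q_{1} u \|_{6,6} \leq 1, \qquad \D(P_{1} u) \lesssim_{\epsilon} M^{3/2}.
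\end{equation}
\end{theorem}

\noindent \emph{Proof:} Note that $M \leq \Lambda^{-2}$ and $M^{1/2} \Lambda \leq \Lambda^{\epsilon/2}$. Fix an integer $k$ with $(k - 3) \epsilon \geq 16$, and let $N_{j} = \kappa (\kappa/L)^{j}$. Implicit constants may depend on $k$, and $c_{\epsilon}$ is chosen last.

We first work on a subinterval containing $t_{0}$ on which
\begin{equation}\label{5.2}
\sup_{t} \E_{1}(u(t)) \leq \Lambda^{2}, \qquad H(N_{2}) \leq \Lambda^{2}.
\end{equation}
For $0 \leq j < k$, rescale so that the frequency $N_{j}/L$ becomes $1$. Then $N_{j}$ becomes $L$ and $N_{j+1}$ becomes $\kappa$. Since $\E_{N_{j}/L} \lesssim \E_{1}$, Theorem $\ref{t4.1}$ applies with $\Lambda$ replaced by a constant multiple of $\Lambda$. Thus
\begin{equation}\label{5.3}
H(N_{j}) \lesssim \Lambda^{\epsilon/2} \big( \Lambda^{2} + H(N_{j+1}) \big).
\end{equation}
By $(\ref{3.2})$ and $(\ref{5.2})$, we have $n \lesssim 1$ in the cases $j = 0$ and $j = 1$. Write $N = \kappa/L$ and $r = Q_{\kappa} u$. Both $Q_{N} u$ and $r$ are averages of $Q_{N_{1}} u$, so $(\ref{4.2})$ gives
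\begin{equation}\label{5.4}
\sup_{y} \| (P_{N} u) r^{y} \|_{2,2} \lesssim 1, \qquad \| Q_{N} u \|_{5,10} + \| r \|_{5,10} \lesssim 1.
\end{equation}

\noindent \textbf{The defect of $v = P_{1} u$:} With $l = P_{\kappa} u$,
$$e(v) = P_{1} (F(u) - F(l)) - (F(v) - F(l)) + P_{1} e(u).$$
Every quintic term on the right contains a factor $r$. Split $u = P_{N} v + Q_{N} u$, and use $(\ref{5.4})$ and $(\ref{4.8})$. This gives
$$\D(v) \lesssim 1 + \sup_{y} \| |u|^{4} r^{y} \|_{1,2} \lesssim 1 + \| v \|_{6,\infty}^{3} \lesssim M + M^{3/4} \D(v)^{1/2}.$$
Hence $\D(v) \lesssim M^{3/2}$, and $K \lesssim M^{3}$.\vspace{5mm}

\noindent \textbf{The bound for $H(N_{k})$:} Apply Lemma $\ref{l4.3}$ with $U = \{ |\xi| \geq N_{k}/2 \}$, $g = N_{k}/4$ and $T_{m} = Q_{N_{k}}^{\pm}$. Its hypothesis holds because $\| \hat{v} \|_{L^{2}(U_{g})} \lesssim \Lambda$. Since $Q_{N_{k}}^{\pm} u = Q_{N_{k}}^{\pm} v + Q_{1}^{\pm} u$,
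$$H(N_{k}) \lesssim H(1) + \sum_{\pm} \sup_{y} \int\!\!\int (|v|^{4} + |Q_{1} u|^{4}) |Q_{N_{k}}^{\pm} v^{y}|^{2} \lesssim M^{3} \leq \Lambda^{-6}.$$
Here we used $(\ref{4.12})$, H{\"o}lder's inequality, and $\| Q_{1} u \|_{6,6}^{6} \lesssim H(1) \lesssim \Lambda^{2}$.\vspace{5mm}

\noindent \textbf{Closing the argument:} Iterating $(\ref{5.3})$ from $j = k - 1$ to $j = 2$,
$$H(N_{2}) \lesssim \Lambda^{2 + \epsilon/2} + \Lambda^{(k-2)\epsilon/2 - 6} \lesssim \Lambda^{2 + \epsilon/2}.$$
By $(\ref{3.2})$ and Theorem $\ref{t3.1}$, $\E_{1}(u(t))$ differs from $\E_{1}(u(t_{0}))$ by $O(\Lambda^{2 + \epsilon/2})$. When $c_{\epsilon}$ is small, both inequalities in $(\ref{5.2})$ therefore hold with $\frac{3}{4} \Lambda^{2}$ on the right.

Their left sides depend continuously on the endpoints of the subinterval, because $u \in C(J; H^{2})$. So $(\ref{5.2})$ holds on all of $J$, and $(\ref{5.1})$ follows from the bounds above. $\Box$\vspace{5mm}

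\noindent \emph{Proof of $(\ref{1.4})$:} For $s = 1$, use conservation of energy and $\| f \|_{6}^{6} \lesssim \| f \|_{2}^{4} \| f_{x} \|_{2}^{2}$.

Let $0 < s < 1$ and $u_{0} \neq 0$. Rescale so that $\| u_{0} \|_{\dot{H}^{s}}^{2} = M$, and put
$$k(R) = \int \min(\xi^{2}, R^{2}) |\hat{u}_{0}|^{2} d\xi \leq M R^{2 - 2s}.$$
By $(\ref{2.4})$ and the embedding $\dot{H}^{1/3} \subset L^{6}$, for $R \geq 1$,
\begin{equation}\label{5.5}
\E_{R}(u_{0}) \lesssim k(R) + M^{3} + M^{3} R^{2 - 6s}.
\end{equation}
Let
$$R_{0} = C_{0} M^{(1 + \epsilon) \max(2, 1/s)},$$
with $C_{0} = C_{0}(s, \epsilon)$ large. For $R \geq R_{0}$, $(\ref{5.5})$ gives $2 R^{-2} \E_{R}(u_{0}) \leq c_{\epsilon} M^{-1-\epsilon}$. Rescale $R$ to $1$ and apply Theorem $\ref{t5.1}$ with $\Lambda^{2} = 2R^{-2} \E_{R}(u_{0})$. We find that
\begin{equation}\label{5.6}
\sup_{t \in \R} \E_{R}(u(t)) \leq 2 \E_{R}(u_{0}) \qquad \text{for all } R \geq R_{0}.
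\end{equation}

For the high frequencies, sum over $R = R_{0}, 2R_{0}, 4R_{0}, \ldots$ to get
$$\int_{|\xi| \geq R_{0}} |\xi|^{2s} |\hat{u}(t)|^{2} d\xi \lesssim \sum_{R} R^{2s - 2} \E_{R}(u_{0}) \lesssim M + M^{3} R_{0}^{2s - 2} + M^{3} R_{0}^{-4s} \lesssim M^{1 + 2s}.$$
For the low frequencies, H{\"o}lder's inequality and $R_{0}^{4s} \geq M^{2}$ give
$$\int_{|\xi| \leq R_{0}} |\xi|^{2s} |\hat{u}(t)|^{2} d\xi \lesssim M^{1-s} \E_{R_{0}}(u_{0})^{s} \lesssim M^{1 + 2s} + M R_{0}^{2s(1-s)}.$$
If $s > \frac{1}{2}$, choose $\epsilon$ so that $2(1 + \epsilon)(1 - s) \leq 1$. Then $R_{0}^{2s(1-s)} \lesssim M^{2s}$. If $s \leq \frac{1}{2}$, then $R_{0}^{2s(1-s)} \lesssim M^{2(1 + \epsilon)(1-s)}$. This proves $(\ref{1.4})$. $\Box$\vspace{5mm}

\noindent We turn to $(\ref{1.3})$. Let $S(\mu) \in [1, \infty]$ be the least number such that
\begin{equation}\label{5.7}
\| u \|_{6,6}^{6} \leq S(\mu) (1 + \D(u))
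\end{equation}
for every approximate solution of mass at most $\mu$, on every compact interval. The function $S$ is nondecreasing, and $S(\beta^{2}) \lesssim 1$ by Lemma $\ref{l2.2}$.

Fix $M \geq 1$. Let $\Lambda^{2} = c_{\epsilon} M^{-1-\epsilon}$ and $\delta = c \Lambda$, where $c$ is a small absolute constant. Note that $M \leq \delta^{-2}$. Below, $C$ denotes constants that depend only on $\epsilon$.

\begin{lemma}\label{l5.2}
For $\beta^{2} \leq \mu \leq M$,
\begin{equation}\label{5.8}
S(\mu) \leq \delta^{-C} S(\mu - \delta^{2}/4).
\end{equation}
\end{lemma}

\noindent \emph{Proof:} Let $u$ have mass at most $\mu$. We may divide $J$ into at most $\delta^{-3}(1 + \D(u))$ intervals with defect at most $\delta^{3}$. So it suffices to bound $\| u \|_{6,6}^{6}$ by the right side of $(\ref{5.8})$ when $\D(u) \leq \delta^{3}$.

If $\| u(t) \|_{2}^{2} \leq 2\delta^{2}$ at some time, then $u$ has mass at most $\beta^{2}$ and Lemma $\ref{l2.2}$ applies. Assume that this does not happen.\vspace{5mm}

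\noindent \textbf{Step 1, the narrowest time:} For each $t \in J$ choose $\xi_{-}(t) < \xi_{+}(t)$ with
$$\int_{\xi < \xi_{-}(t)} |\hat{u}(t)|^{2} d\xi = \int_{\xi > \xi_{+}(t)} |\hat{u}(t)|^{2} d\xi = \frac{\delta^{2}}{2}.$$
The interval between these points carries mass at least $\delta^{2}$, and the functions $\hat{u}(t)$ form a compact subset of $L^{2}$. Hence $\inf_{t} (\xi_{+} - \xi_{-}) > 0$. After a rescaling and a Galilean transformation, we may assume that
\begin{equation}\label{5.9}
\xi_{+}(t) - \xi_{-}(t) \geq \delta^{4} \ \text{ for all } t \in J, \qquad |\xi_{\pm}(t_{0})| \leq \delta^{4} \ \text{ for some } t_{0} \in J.
\end{equation}
By $(\ref{2.4})$ and Bernstein's inequality,
$$\E_{1}(u(t_{0})) \lesssim \delta^{2} + M^{3} \delta^{8} \lesssim \delta^{2}.$$
So Theorem $\ref{t5.1}$ applies if $c$ is small. For $v = P_{1} u$ it gives $\| u - v \|_{6,6} \leq 1$ and $\D(v) + K \leq \delta^{-C}$. It remains to estimate $\| v \|_{6,6}$.\vspace{5mm}

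\noindent \textbf{Step 2, freezing the frequencies:} Let $g = \delta^{7}$. By $(\ref{4.10})$, we can divide $J$ into at most $\delta^{-C}$ intervals $J'$ on which
$$\int_{J'} \big( g^{-3} \| v \|_{\infty}^{3} \| \rho_{x} \|_{2} + \| e(v) \|_{2} \big) dt \leq \delta^{4}.$$
Let $m$ be any $g$-regular symbol. The potential $|v|^{4}$ in $(\ref{4.9})$ is real, so $\| T_{m} v(t) \|_{2}$ varies by $O(\delta^{4})$ on $J'$. Its square therefore varies by $O(M^{1/2} \delta^{4}) = O(\delta^{3})$.\vspace{5mm}

\noindent \textbf{Step 3, the cut:} Fix $J'$ and $t_{1} \in J'$. From here on, norms are taken over $J'$.

By $(\ref{5.9})$, the interval $[\xi_{-}(t_{1}), \xi_{+}(t_{1})]$ contains $\gtrsim \delta^{-3}$ disjoint intervals of length $8g$. On one of them, say $[\xi_{\ast} - 4g, \xi_{\ast} + 4g]$, the mass of $\hat{v}(t_{1})$ is $O(M \delta^{3}) \leq \beta^{2}/4$. Let $U = [\xi_{\ast} - 2g, \xi_{\ast} + 2g]$. Apply Step 2 to a symbol that equals $1$ on $U_{g}$ and is supported in $[\xi_{\ast} - 4g, \xi_{\ast} + 4g]$. We see that $\| \hat{v}(t) \|_{L^{2}(U_{g})} \leq \beta$ throughout $J'$.

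Choose $g$-regular symbols with $m_{-} + m_{0} + m_{+} = 1$, where $m_{0}$ is supported in $U$ and $m_{\pm}$ is supported in $\pm(\xi - \xi_{\ast}) \geq g$. Write $v = v_{-} + v_{0} + v_{+}$ for the corresponding decomposition. By Lemma $\ref{l4.3}$ and $(\ref{4.11})$,
\begin{equation}\label{5.10}
\| v_{0} \|_{6,6}^{6} + \sup_{y} \| |v|^{4} v_{0}^{y} \|_{1,2} + \| v_{+} v_{-} \|_{2,2} \leq \delta^{-C}.
\end{equation}

At time $t_{1}$, we have $|\hat{v}_{+}| \leq |\hat{u}|$, and $\hat{v}_{+}$ vanishes to the left of $\xi_{-}(t_{1})$. So $\| v_{+}(t_{1}) \|_{2}^{2} \leq \mu - \delta^{2}/2$. By Step 2, $v_{+}$ has mass at most $\mu - \delta^{2}/4$ on $J'$.

Next, $(\ref{4.9})$ gives
$$e(v_{+}) = (|v|^{4} - |v_{+}|^{4}) v_{+} + [T_{m_{+}}, |v|^{4}] v + T_{m_{+}} e(v).$$
The last two terms are $O(\delta^{4})$ in $L^{1}_{t} L^{2}_{x}$. The first is bounded pointwise by a constant times
$$(|v|^{3} + |v_{+}|^{3}) |v_{+} v_{-}| + (|v|^{4} + |v_{+}|^{4}) |v_{0}|.$$
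The function $v_{+}$ is the convolution of $v$ with a kernel of $L^{1}$ norm $O(g^{-3})$. Hence $(\ref{4.8})$ and $(\ref{5.10})$ give $\D(v_{+}) \leq \delta^{-C}$. The same statements hold for $v_{-}$.

By the definition $(\ref{5.7})$,
$$\| v_{\pm} \|_{L^{6}(J' \times \R)}^{6} \leq \delta^{-C} S(\mu - \delta^{2}/4).$$
Add the bound for $v_{0}$ from $(\ref{5.10})$, and sum over the intervals $J'$. This proves the lemma. $\Box$\vspace{5mm}

\noindent \emph{Proof of $(\ref{1.3})$:} Starting from $\mu = M$, apply Lemma $\ref{l5.2}$ until the mass is below $\beta^{2}$. This takes $O(M \delta^{-2}) = O_{\epsilon}(M^{2 + \epsilon})$ steps, and $\log(1/\delta) \lesssim_{\epsilon} \log(2M)$. Therefore
$$S(M) \leq \exp\big(C M^{2 + \epsilon} \log(2M)\big).$$
An exact solution has defect zero, so $\| u \|_{6,6}^{6} \leq S(M)$ on every compact interval. Since $\epsilon$ is arbitrary, $(\ref{1.3})$ follows. By the reduction in $\S 2$, Theorem $\ref{t1.1}$ is proved. $\Box$

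\section{Proof of Theorem $\ref{t1.2}$}
\noindent The data are real, with mass $M$ and energy $E \lesssim M^{3}$. Also $\| x u_{0} \|_{2}^{2} = M/2$ and $\| u_{0} \|_{\dot{H}^{s}}^{2} \sim M$. The virial and pseudoconformal identities (see \cite{C}) are
\begin{equation}\label{6.1}
\| x u(t) \|_{2}^{2} = \frac{M}{2} + 8Et^{2}, \qquad \| x e^{-it\Delta} u(t) \|_{2}^{2} + \frac{4}{3} t^{2} \| u(t) \|_{6}^{6} = \frac{M}{2}.
\end{equation}

For $|t| \leq 1/M$, the first identity shows that half of the mass lies in a fixed bounded interval. By H{\"o}lder's inequality, $\| u(t) \|_{6}^{6} \gtrsim M^{3}$ at these times. This gives the first bound in $(\ref{1.5})$.

For the second, fix $t > 0$ and let $w = e^{-it\Delta} u(t)$ and $\tilde{w} = e^{ix^{2}/4t} w$. The formula for the free propagator gives
$$|u(t,x)| = (2t)^{-1/2} |\widehat{\tilde{w}}(x/2t)|.$$
By the second identity in $(\ref{6.1})$,
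$$\| \widehat{\tilde{w}} \|_{6}^{6} = 4t^{2} \| u(t) \|_{6}^{6} \lesssim M, \qquad \| \tilde{w} - w \|_{2} \lesssim t^{-1/2} \| xw \|_{2} \lesssim (M/t)^{1/2}.$$
Since $|\hat{u}(t)| = |\hat{w}|$, H{\"o}lder's inequality yields
$$\| \hat{u}(t) \|_{L^{2}(|\xi| \leq cM)} \lesssim (cM)^{1/3} M^{1/6} + (M/t)^{1/2}.$$
If $c$ is small and $t$ is large, at least half of the mass thus has frequency greater than $cM$. Hence $\| u(t) \|_{\dot{H}^{s}}^{2} \gtrsim M^{1 + 2s}$. $\Box$

\begin{thebibliography}{99}

\bibitem{B} J. Bourgain, Global wellposedness of defocusing critical nonlinear Schr{\"o}dinger equation in the radial case, \emph{J. Amer. Math. Soc.} 12 (1999), 145--171.

\bibitem{C} T. Cazenave, \emph{Semilinear Schr{\"o}dinger equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{CW} T. Cazenave and F. Weissler, Some remarks on the nonlinear Schr{\"o}dinger equation in the critical case, Lecture Notes in Math. 1394, Springer, 1989, 18--29.

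\bibitem{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, \emph{J. Funct. Anal.} 179 (2001), 409--425.

\bibitem{CGT} J. Colliander, M. Grillakis and N. Tzirakis, Tensor products and correlation estimates with applications to nonlinear Schr{\"o}dinger equations, \emph{Comm. Pure Appl. Math.} 62 (2009), 920--968.

\bibitem{CKSTT1} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Almost conservation laws and global rough solutions to a nonlinear Schr{\"o}dinger equation, \emph{Math. Res. Lett.} 9 (2002), 659--682.

\bibitem{CKSTT2} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global well-posedness and scattering for the energy-critical nonlinear Schr{\"o}dinger equation in $\R^{3}$, \emph{Ann. of Math.} 167 (2008), 767--865.

\bibitem{DPST} D. De Silva, N. Pavlovi{\'c}, G. Staffilani and N. Tzirakis, Global well-posedness and polynomial bounds for the defocusing $L^{2}$-critical nonlinear Schr{\"o}dinger equation in $\R$, arXiv:math/0702707.

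\bibitem{D1} B. Dodson, Global well-posedness for the defocusing, quintic nonlinear Schr{\"o}dinger equation in one dimension, arXiv preprint, October 2009.

\bibitem{D2} B. Dodson, Global well-posedness and scattering for the defocusing, $L^{2}$-critical, nonlinear Schr{\"o}dinger equation when $d = 1$, \emph{Amer. J. Math.} 138 (2016), 531--569.

\bibitem{DMR} T. Duyckaerts, F. Merle and S. Roudenko, Maximizers for the Strichartz norm for small solutions of mass-critical NLS, arXiv:1007.0297.

\bibitem{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, \emph{Ann. Sci. {\'E}c. Norm. Sup{\'e}r.} 42 (2009), 261--290.

\bibitem{SZ} Q. Su and Z. Zhao, Global well-posedness and scattering for the three-dimensional defocusing cubic Schr{\"o}dinger equation in $H^{s}$, $s > \frac{1}{2}$, arXiv:2609.24830.

\bibitem{T1} T. Tao, \emph{Nonlinear dispersive equations: local and global analysis}, CBMS Regional Conference Series 106, Amer. Math. Soc., 2006.

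\bibitem{T2} T. Tao, Global well-posedness and scattering for the higher-dimensional energy-critical nonlinear Schr{\"o}dinger equation for radial data, \emph{New York J. Math.} 11 (2005), 57--80.

\bibitem{TVZ} T. Tao, M. Visan and X. Zhang, Minimal-mass blowup solutions of the mass-critical NLS, \emph{Forum Math.} 20 (2008), 881--919.

\bibitem{W1} J. Wang, A new proof of global well-posedness for the mass-critical nonlinear Schr{\"o}dinger equation and its extension to Hamiltonian systems, arXiv:2611.41180.

\bibitem{W2} J. Wang, Global well-posedness and scattering for defocusing nonlinear Schr{\"o}dinger equations on $\R^{2}$ at almost critical regularity, arXiv:2612.17276.

\end{thebibliography}

\end{document}
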